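\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathbb W}
\renewcommand{\L}{\mathcal L}
\newcommand{\Lb}{\overline{\mathcal L}}
\newcommand{\C}{\mathcal C}
\newcommand{\w}{\mathfrak w}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\renewcommand{\i}{\mathbf i}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

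\title{Discrete $\beta$--ensembles without off--criticality or analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the central limit theorem for global fluctuations of discrete $\beta$--ensembles for all $\beta>0$, potentials of class $C^{1,1}$ and Lipschitz test functions, allowing the equilibrium measure to be critical in the bulk and at the edges. For irrational $\beta$ neither regularity exponent can be lowered. For every analytic confining potential, the fluctuations split into the universal Gaussian field and an independent, tight, lattice--valued part. The method also gives the central limit theorem for critical continuous log--gases.

The main tool is a coupling under which a Lipschitz tilt of the measure changes the counting function by a bounded amount.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

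\section{Introduction}

\subsection{Continuous log--gases}
Fix $\theta=\beta/2>0$ and a continuous potential $V$ such that
\begin{equation}\label{eq_growth}
\liminf_{|x|\to\infty} V(x)/\ln|x|>2\theta .
\end{equation}
The continuous log--gas is the law of $x_1<\dots<x_N$ with density proportional to
\begin{equation}\label{eq_cont}
\prod_{i<j}(x_j-x_i)^{2\theta}\prod_{i=1}^N e^{-NV(x_i)}.
\end{equation}
Its empirical measure $\mu_N=\frac1N\sum_i\delta_{x_i}$ converges to the \emph{equilibrium measure} $\mu$, whose density we denote by $\mu(x)$. For a suitable constant, the \emph{effective potential}
\begin{equation}\label{eq_zeta}
\zeta(x)=V(x)-2\theta\int\ln|x-y|\,\mu(dy)-\mathrm{const}
\end{equation}
is nonnegative and vanishes on the support of $\mu$. We call $K=\{\zeta=0\}$ the \emph{contact set}.

Global fluctuations are described by the linear statistics
$$
\L_f=\sum_{i=1}^N f(x_i),\qquad \Lb_f=\L_f-\E\L_f .
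$$
When $K=[a_-,a_+]$, one expects the $\Lb_f$ to be asymptotically Gaussian with covariance
\begin{equation}\label{eq_cov_one}
\C(f,g)=\frac1{4\theta}\sum_{n\ge1}n\hat f_n\hat g_n,\qquad
\hat f_n=\frac2\pi\int_0^\pi f\Bigl(\frac{a_++a_-}2+\frac{a_+-a_-}2\cos t\Bigr)\cos(nt)\,dt .
\end{equation}
Johansson \cite{J} proved this for a class of polynomial potentials using loop equations. Later work covers analytic potentials \cite{BoG1}, \cite{Shch}, the case $V\in C^6$, $f\in C^4$ \cite{BLS}, the case $V\in C^7$, $f\in C^{1,\eps}$ \cite{AHMP}, and $V=|x|^p$ with $p\ge2$ \cite{DMP}. Rougher test functions for the quadratic potential are studied in \cite{Zh}.

These results are for \emph{off--critical} measures: the density has to be positive in $(a_-,a_+)$ and to vanish exactly like a square root at $a_\pm$. The exception is \cite{BLS}, which allows some critical measures but then imposes linear constraints on $f$. Whether the theorem holds at criticality is raised as an open question in \cite{BL}; see also \cite[Section 1.1]{BoGG}. Our first result answers it. Recall that a set is \emph{polar} if it has zero logarithmic capacity. Countable sets are polar.

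\begin{theorem}\label{Theorem_cont}
Assume \eqref{eq_growth} and that $V'$ is locally Lipschitz. Suppose that $K=[a_-,a_+]$ and that the zeros of $\mu(x)$ in $(a_-,a_+)$ form a polar set. Then under \eqref{eq_cont} the variables $\Lb_f$, for bounded Lipschitz $f$, converge jointly, in distribution and in moments, to centered Gaussian variables with covariance \eqref{eq_cov_one}.
\end{theorem}

\subsection{Discrete log--gases}
Our main object is the discretization of \eqref{eq_cont} introduced by Borodin, Gorin and Guionnet \cite{BGG}:
\begin{equation}\label{eq_disc}
\P(\ell_1,\dots,\ell_N)=\frac1{Z_N}\prod_{i<j}
\frac{\Gamma(\ell_j-\ell_i+1)\Gamma(\ell_j-\ell_i+\theta)}{\Gamma(\ell_j-\ell_i)\Gamma(\ell_j-\ell_i+1-\theta)}
\prod_{i=1}^N w(\ell_i;N).
\end{equation}
Here $\ell_i=\lambda_i+\theta i$ with integers $\lambda_1\le\dots\le\lambda_N$, and we set $x_i=\ell_i/N$. Measures of this form occur in random tilings and in asymptotic representation theory. The equilibrium density now obeys $0\le\mu(x)\le\theta^{-1}$. The constant in \eqref{eq_zeta} is chosen so that $\mu(x)=0$ where $\zeta>0$ (\emph{voids}) and $\mu(x)=\theta^{-1}$ where $\zeta<0$ (\emph{saturated regions}). Maximal intervals on which $0<\mu(x)<\theta^{-1}$ are \emph{bands}. We keep the notation $K=\{\zeta=0\}$.

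The main theorem of \cite{BGG} is a central limit theorem for \eqref{eq_disc}, derived from equations going back to Nekrasov \cite{N}. It requires an analytic weight, analytic test functions, and an off--criticality condition \cite[Assumption 4]{BGG}. Under similar hypotheses on the ensemble, Guionnet and Huang \cite{GH} proved rigidity and edge universality. The most general theory is that of Borot, Gorin and Guionnet \cite{BoGG}, which allows several repulsion intensities and fluctuating filling fractions. Its central limit theorems are again analytic and off--critical. For $\theta=1$ there is also the approach through recurrence coefficients of Breuer and Duits \cite{BD}.

\subsection{Global fluctuations: one cut case}
We first take $w(x;N)=e^{-NV(x/N)}$, where
\begin{equation}\label{eq_line}
V'\text{ is locally Lipschitz, \eqref{eq_growth} holds, and }V(x)\text{ is monotone for large }|x|.
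\end{equation}

\begin{theorem}\label{Theorem_one_cut}
Assume \eqref{eq_line}. Suppose that $K=[a_-,a_+]$ and that the points of $(a_-,a_+)$ where $\mu(x)\in\{0,\theta^{-1}\}$ form a polar set. Then the conclusion of Theorem \ref{Theorem_cont} holds under \eqref{eq_disc}. For real analytic $V$ the polarity condition is automatic, and it suffices that $K$ be connected.
\end{theorem}

This contains \cite[Theorem 1.3]{BGG}, whose off--criticality condition forces $\zeta$ to be strictly monotone on each side of the band. Bands may now touch, and nothing is assumed about the density at the edges. For instance, the theorem applies to $V(x)=\theta\bigl(\frac14(x/\theta)^4-(x/\theta)^2\bigr)$, whose equilibrium density has a double zero at the origin.

The regularity exponents are the best possible for a statement covering all $\theta$. The next theorem concerns the general--$\theta$ Krawtchouk ensemble, defined in Section \ref{Section_sharp}. By Theorem \ref{Theorem_main} below, the central limit theorem for Lipschitz functions holds for this ensemble, and it persists when a $C^{1,1}$ function is added to the potential, provided that $K$ remains the closure of one band.

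\begin{theorem}\label{Theorem_sharp}
Let $\theta$ be irrational and let $w_0$ be the Krawtchouk weight \eqref{eq_Kraw}.
\begin{enumerate}
\item There is $f\in\bigcap_{\alpha<1}C^\alpha$ such that, for the weight $w_0$, no choice of constants $c_N$ makes $\L_f-c_N$ tight.
\item There are $W\in\bigcap_{\alpha<1}C^{1,\alpha}$ and $f\in C^\infty$ such that, for the weight $w_0(x;N)e^{-NW(x/N)}$, the set $K$ is the closure of one band and $\C(f,f)>0$, but $\liminf_{N}\Var\L_f=0$.
\end{enumerate}
\end{theorem}

\subsection{Several cuts}
When $K$ is disconnected, the numbers of particles near its components can fluctuate. We show that this is the only obstruction to Gaussianity.

\begin{theorem}[see Theorem \ref{Theorem_main}]\label{Theorem_analytic}
Let $V$ be any real analytic potential satisfying \eqref{eq_line}. Then $K$ has finitely many components, separated by $\g\ge0$ gaps. Under \eqref{eq_disc}, for bounded Lipschitz $f$,
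$$
\Lb_f=X_f+\sum_{s=1}^{\g}\overline H_s\int f'(x)\omega_s(x)\,dx .
$$
Here the $\omega_s$ are the harmonic measures of the gaps, and the $\overline H_s$ are tight and asymptotically lattice--valued. The $X_f$ are asymptotically Gaussian with covariance \eqref{eq_cov} and asymptotically independent of the $\overline H_s$.
\end{theorem}

Theorem \ref{Theorem_main} also treats weights on several intervals with fixed filling fractions, which is the setting of \cite[Theorem 1.6]{BGG}. It allows potentials $V_N\to V$ with no rate of convergence, so it covers double scaling limits at critical points.

We do not identify the law of the $\overline H_s$. In the analytic off--critical case it is a discrete Gaussian \cite{BoGG}; see \cite{Shch}, \cite{BoG2} for continuous log--gases. We also do not compute the expansion of $\E\L_f$.

\subsection{Method and organization of the paper}
We tilt the measure by $e^{\L_g}$ and study the change $u$ in the mean counting function. The loop equations give an elliptic equation for $u$, but only away from the critical points, and so they admit spurious solutions. All of these are unbounded. We exclude them by showing that $u$ is bounded uniformly in $N$. The reason is that shifting all labels by $m$ leaves $m$ unmatched particles at each end of the system, and for large fixed $m$ their repulsion outweighs the tilt.

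The comparison is made with Holley's coupling of Markov chains \cite{Ho}. Comparing vertically shifted height functions is standard for random surfaces \cite{She}, and positive association of log--gases is discussed in \cite{BKM}. To avoid analyticity we read Nekrasov's equation as an identity between Kerov's transition measures \cite{Ke}, and we bound their variation by an argument modeled on Calder\'on's commutator estimate \cite{Ca}.

Section \ref{Section_toy} presents the method for continuous log--gases. Sections \ref{Section_setup}--\ref{Section_CLT} treat the general discrete model. Section \ref{Section_examples} deduces Theorems \ref{Theorem_one_cut} and \ref{Theorem_analytic} and constructs the counterexamples. Throughout, $c$ and $C$ are positive constants independent of $N$, and $N$ is large.

\section{Toy example: the continuous log--gas}\label{Section_toy}

In this section we prove Theorem \ref{Theorem_cont}. The three lemmas below are stated so that they also apply to the discrete model.

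\subsection{A Dirichlet problem}
Let $P_\eta$ be the Poisson kernel of the upper half--plane. For a bounded compactly supported function $u$ put
$$
G(z)=\int\frac{\mu(dy)}{z-y},\qquad D_u(z)=\int\frac{u(y)\,dy}{(z-y)^2}.
$$
Since $-D_u$ is the derivative of the Cauchy integral of an $L^2$ function, $D_u(\cdot+\i\eta)$ converges as $\eta\downarrow0$ in the Sobolev space $H^{-1}(\R)$. We denote the limit by $D_u(\cdot+\i0)$. Multiplication is continuous from $H^1_{\rm loc}\times H^{-1}_{\rm loc}$ to $H^{-1}_{\rm loc}$.

\begin{lemma}\label{Lemma_reg}
Suppose that $\zeta=0$ on an open interval $I$ where $V'$ is locally Lipschitz. Then $G(\cdot+\i\eta)\to \frac{V'}{2\theta}-\i\pi\mu$ in $H^1_{\rm loc}(I)$. In particular, $\mu$ has a continuous density on $I$.
\end{lemma}
\begin{proof}
The function $U(z)=\int\ln|z-y|\,\mu(dy)$ is the Poisson integral of $U|_\R$, and $G=2\partial_zU$. Take $\chi\in C_c^\infty(I)$. Then $\chi U\in H^2(\R)$, so the gradient of $P_\eta*(\chi U)$ converges in $H^1(\R)$. The Poisson integral of $(1-\chi)U$ extends harmonically across the interior of $\{\chi=1\}$. This proves convergence. The real part of the limit is $U'=V'/(2\theta)$, and the imaginary part is given by Stieltjes inversion.
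\end{proof}

Let $\Sigma$ be a finite union of bounded open intervals with disjoint closures, and let $\Omega=(\mathbb C\setminus\R)\cup\Sigma$. Let $\mathcal G$ be the Dirichlet Green function of $\Omega$, normalized by $-\Delta\mathcal G(\cdot,y)=2\pi\delta_y$. Set
\begin{equation}\label{eq_cov}
\C(f,g)=\frac1{2\pi^2\theta}\iint_{\Sigma\times\Sigma}\mathcal G(x,y)f'(x)g'(y)\,dx\,dy .
\end{equation}
For $\Sigma=(-1,1)$ the cosine maps a strip onto $\Omega$, and $\mathcal G(\cos s,\cos t)=2\sum_{n\ge1}\sin(ns)\sin(nt)/n$. Thus \eqref{eq_cov} reduces to \eqref{eq_cov_one} for one interval. For an open interval $A\subset\R\setminus\Sigma$, let $\omega_A$ be the harmonic measure of $A$ in $\Omega$, extended to $\R\setminus\Sigma$ as the indicator of $A$.

\begin{lemma}\label{Lemma_unique}
Let $S\subset\Sigma$ be relatively closed and polar, and let $g$ be smooth. Suppose that $u\in L^\infty(\R)$ equals a finite sum $\sum_s c_s\mathbf 1_{A_s}$ on $\R\setminus\Sigma$, where the $A_s$ are bounded open intervals in $\R\setminus\Sigma$, and that
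\begin{equation}\label{eq_linear}
2\theta\Re D_u(\cdot+\i0)+g'=0\quad\text{on }\Sigma\setminus S .
\end{equation}
Then, almost everywhere on $\Sigma$,
$$
u(x)=\frac1{2\pi^2\theta}\int_\Sigma\mathcal G(x,y)g'(y)\,dy+\sum_s c_s\omega_{A_s}(x).
$$
\end{lemma}
\begin{proof}
Put $\tilde u(x+\i\eta)=P_{|\eta|}*u(x)$. For $\eta>0$ we have $\partial_\eta\tilde u=\pi^{-1}\Re D_u$. Hence \eqref{eq_linear} says that $\Delta\tilde u=-(\pi\theta)^{-1}g'(x)\delta(\eta)$ in $\Omega\setminus S$, in the sense of distributions. The claimed expression, viewed as a function on $\Omega$, is bounded and has the same Laplacian. By Weyl's lemma the difference of the two is a bounded harmonic function on $\Omega\setminus S$. Closed polar sets are removable for such functions, so it extends harmonically to $\Omega$. It tends to zero at all but finitely many boundary points, and the extended maximum principle shows that it vanishes. (For these two facts see \cite[Section 3.6]{Ra}.) Finally, $P_\eta*u\to u$ almost everywhere.
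\end{proof}

\subsection{Coupling with shifted labels}
Let $\W$ be a finite set of increasing real $N$--tuples which is connected under the \emph{jumps} $\ell\mapsto\ell\pm e_i$. Let $\P,\P'$ be positive probability measures on $\W$, extended by zero outside it. Fix an integer $m\ge1$ and $\delta\ge0$. Call a pair $(\ell,\ell')\in\W^2$ \emph{ordered} if
\begin{equation}\label{eq_ordered}
\ell'_{i-m}-\delta\le\ell_i\quad\text{and}\quad \ell_{i-m}-\delta\le\ell'_i,\qquad m<i\le N .
\end{equation}

\begin{lemma}\label{Lemma_Holley}
Suppose that the following holds for each ordered pair and each $i$ with $\ell_i<\ell'_{i-m}-\delta+1$:
\begin{enumerate}
\item[(a)] $\ell_i=\ell'_{i-m}-\delta$;
\item[(b)] if $\ell-e_i\in\W$, then $\ell'-e_{i-m}\in\W$;
\item[(c)] $\P(\ell+e_i)/\P(\ell)\ge\P'(\ell'+e_{i-m})/\P'(\ell')$.
\end{enumerate}
Suppose the same with $\P$ and $\P'$ exchanged. Then some coupling of $\P$ and $\P'$ is supported on ordered pairs.
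\end{lemma}
\begin{proof}
Let each allowed left jump of $\ell$ have rate $1$, and let the right jump of $\ell_i$ have rate $\P(\ell+e_i)/\P(\ell)$. This chain is irreducible and reversible for $\P$. Define the chain for $\P'$ in the same way.

In an ordered pair, match two particles if they give equality in \eqref{eq_ordered}. A particle has at most one partner, since $\ell'_{i-m}-\delta=\ell_i=\ell'_{i+m}+\delta$ is impossible. Let partners jump together, in each direction, at the smaller of their two rates. Let the excess rates, and the rates of unmatched particles, produce single jumps. By (b) and (c), no transition violates an inequality in \eqref{eq_ordered} which is an equality. By (a), every other inequality has slack at least $1$, and a transition changes the slack by at most $1$.

We have obtained a Markov chain on the finite set of ordered pairs. This set is nonempty because it contains the diagonal. Any stationary law of the chain has marginals $\P$ and $\P'$.
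\end{proof}

Now restrict \eqref{eq_cont} to $[-L,L]^N$. Let $\P^g$ be the measure proportional to $e^{\L_g}\P$, and let
$$
h(x)=\#\{i: x_i>x\}
$$
be the counting function. In a coupling, $h'$ and $\mu_N'$ denote the counting function and empirical measure of the second configuration.

\begin{proposition}\label{Prop_coupling_cont}
For continuous $V$ and Lipschitz $g$, the measures $\P$ and $\P^g$ can be coupled so that $\sup_x|h'(x)-h(x)|\le m$, where $m=1+\lceil 2L\|g'\|_\infty/\theta\rceil$.
\end{proposition}
\begin{proof}
Restrict both densities to the configurations $x_i=\eps\ell_i$ with distinct $\ell_i\in\Z$, and apply Lemma \ref{Lemma_Holley} with $\delta=0$. Condition (a) is clear. Suppose that $\ell_i=\ell'_{i-m}=t$. The inequalities \eqref{eq_ordered} for the neighboring labels give (b). They also show that $\ell_i$ can jump right whenever $\ell'_{i-m}$ can, so assume that both can.

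Put $y_j=\ell'_{j-m}-\delta$, with the conventions $y_j=-\infty$ for $j\le m$ and $\ell_j=+\infty$ for $j>N$. The contribution of the pair interaction to the logarithm of the ratio of the two sides of (c) is
\begin{equation}\label{eq_gain}
\sum_{j=1}^{i-1}\bigl[\kappa(t-\ell_j)-\kappa(t-y_j)\bigr]
+\sum_{j=i+1}^{N+m}\bigl[\kappa(y_j-t-1)-\kappa(\ell_j-t-1)\bigr],
\end{equation}
where $\kappa(d)=2\theta\ln(1+1/d)$. Each bracket is nonnegative, because $y_j\le\ell_j$ and $\kappa$ decreases. For small $\eps$, each of the first $m$ brackets is at least $\kappa(2L/\eps)\ge\theta\eps/(2L)$. The contributions of $V$ cancel, and that of $g$ is at most $\eps\|g'\|_\infty$ in absolute value. This proves (c), and the same computation applies with the measures exchanged. A weak limit point of the couplings as $\eps\to0$ satisfies $x'_{i-m}\le x_i$ and $x_{i-m}\le x'_i$.
\end{proof}

We record the consequences of such a coupling. Define the \emph{response} $u_N^g$ and the function $\Psi_N$ by
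$$
u_N^g(x)=\E^gh(x)-\E h(x),\qquad \Psi_N(g)=\ln\E\exp\Lb_g .
$$
The values of $\L_f$ at two configurations differ by $\int f'(x)(h'(x)-h(x))\,dx$. Therefore
\begin{equation}\label{eq_response}
\|u^g_N\|_\infty\le C(1+\|g'\|_\infty),\qquad \frac{d}{dt}\Psi_N(g+tf)=\int f'u_N^{g+tf}\,dx .
\end{equation}
Taking norms over a fixed interval which contains all the particles, we get
\begin{equation}\label{eq_equicont}
|\Psi_N(g+f)-\Psi_N(g)|\le C\bigl(1+\|g'\|_\infty+\|f'\|_\infty\bigr)\|f'\|_{L^1}.
\end{equation}
In particular, $\Psi_N(g)$ is bounded in $N$. It is also nonnegative, so the Cauchy--Schwarz inequality gives, for fixed $g$ and every event $\mathcal A$,
\begin{equation}\label{eq_contig}
\P^g(\mathcal A)\le C\,\P(\mathcal A)^{1/2}.
\end{equation}

\subsection{Proof of Theorem \ref{Theorem_cont}}
We use two standard facts. First, $\mu_N\to\mu$ in probability \cite[Theorem 2.6.1]{AGZ}. Second, any given neighborhood of the interval $K$ contains all the particles with probability at least $1-e^{-cN}$ \cite[Proposition 2.1]{BoG1}. As the test functions are bounded, we may therefore restrict the particles to $[-L,L]$, where $K\subset(-L,L)$. By \eqref{eq_contig} both facts remain true under $\P^g$.

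Fix a smooth $g$, and let $u$ be a weak--$*$ limit point of $u_N^g$ in $L^\infty$. Then $u=0$ outside $K$. Let $\Sigma=(a_-,a_+)$, take $\psi\in C_c^\infty(\Sigma)$, and put $\psi^{[1]}(x,y)=\frac{\psi(x)-\psi(y)}{x-y}$. Integration by parts gives the loop equation
$$
\E^g\Bigl[\theta\sum_{i,j}\psi^{[1]}(x_i,x_j)-N\L_{V'\psi}+(1-\theta)\L_{\psi'}+\L_{g'\psi}\Bigr]=0 .
$$
Subtract the same equation for $g=0$ and divide by $N$. In the coupling, the difference of the two double sums, divided by $N$, equals
$$
\int\bigl(h'(x)-h(x)\bigr)\int\partial_x\psi^{[1]}(x,y)\,(\mu_N+\mu_N')(dy)\,dx .
$$
The first factor is bounded. The inner integral is bounded and converges in probability, uniformly in $x$. Hence
$$
\int u(x)\frac d{dx}\Bigl[2\theta\int\psi^{[1]}(x,y)\mu(dy)-V'(x)\psi(x)\Bigr]dx+\int g'\psi\,d\mu=0 .
$$
By Lemma \ref{Lemma_reg}, we have $\psi\mu\in H^1(\R)$, and the bracket equals $-2\theta\,\mathrm{p.v.}\!\int\frac{\psi(y)\mu(y)}{x-y}dy$. The Hilbert transform is antisymmetric and commutes with differentiation, so the last equation reads
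$$
\bigl\langle 2\theta\Re D_u(\cdot+\i0)+g',\ \psi\mu\bigr\rangle=0 .
$$
Off the zero set $S$ of the density we have $1/\mu\in H^1_{\rm loc}$. This yields \eqref{eq_linear}, and Lemma \ref{Lemma_unique} identifies $u$. Thus $\int f'u_N^g\,dx\to\C(f,g)$ along the whole sequence.

For smooth $f$, \eqref{eq_response} and bounded convergence now give $\Psi_N(f)\to\int_0^1 t\,\C(f,f)\,dt=\frac12\C(f,f)$. Mollification and \eqref{eq_equicont} extend this to Lipschitz $f$. Convergence of the Laplace transforms implies the theorem. \qed

\section{General setup}\label{Section_setup}

\subsection{Definition of the system}
We use the state space of \cite{BGG}. Fix $k\ge1$. For each $N$ take disjoint intervals $(a_q(N),b_q(N))$, $1\le q\le k$, ordered from left to right. Split the labels $1,\dots,N$ into $k$ consecutive groups of sizes $n_q(N)$. The set $\W_N$, assumed nonempty, consists of the tuples $\ell$ such that:
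\begin{itemize}
\item $\ell_i-a_q(N)\in\Z_{>0}$ if $i$ is the first label of group $q$;
\item $b_q(N)-\ell_i\in\Z_{>0}$ if $i$ is the last label of group $q$;
\item $\ell_{i+1}-\ell_i-\theta\in\Z_{\ge0}$ if $i$ and $i+1$ are in the same group.
\end{itemize}
The measure $\P$ on $\W_N$ is given by \eqref{eq_disc} with $w(x;N)=e^{-NV_N(x/N)}$. The notations $h$, $\P^g$, $u_N^g$, $\Psi_N$ keep their meaning, with $x_i=\ell_i/N$.

Write the pair factor in \eqref{eq_disc} as $\exp\w(\ell_j-\ell_i)$. For $d\ge\theta$, Stirling's formula gives $\w(d)=2\theta\ln d+O(1/d)$. From now on,
\begin{equation}\label{eq_kappa}
\kappa(d)=\w(d+1)-\w(d)=\ln\Bigl(1+\frac\theta d\Bigr)+\ln\Bigl(1+\frac\theta{d+1-\theta}\Bigr)=\frac{2\theta}d+O(d^{-2}).
\end{equation}

\subsection{List of assumptions}

\begin{assumption}\label{Ass_intervals}
We have $a_q(N)/N\to\hat a_q$, $b_q(N)/N\to\hat b_q$ and $n_q(N)/N\to\hat n_q$. The intervals $J_q=[\hat a_q,\hat b_q]$ are disjoint, and $0<\theta\hat n_q<\hat b_q-\hat a_q$.
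\end{assumption}

Let $J=\bigcup_qJ_q$, and let $J^\circ$ be its interior.

\begin{assumption}\label{Ass_potential}
On each interval $a_q(N)+1\le Nx\le b_q(N)-1$ the function $V_N$ has a Lipschitz derivative, and
$$
|V_N''(x)|\le \frac{C}{\min\bigl(x-a_q(N)/N,\ b_q(N)/N-x\bigr)} .
$$
There is a function $V$ on $J^\circ$ such that $V_N\to V$ pointwise and $V_N''\to V''$ in $L^1_{\rm loc}(J^\circ)$.
\end{assumption}

This allows singularities of type $x\ln x$ at the endpoints. After normalization of the weight and truncation of unbounded supports, it holds in all the examples of \cite[Section 9]{BGG}. It implies that $V'$ is locally Lipschitz, that $V_N'\to V'$ locally uniformly, and that $V_N'$ grows at most logarithmically at the endpoints, uniformly in $N$. So the $V_N'$ are uniformly integrable, $V$ extends continuously to $J$, and $V_N(x_N)\to V(x)$ whenever $x_N\to x$.

Let $\Theta$ be the set of measures on $J$ with density in $[0,\theta^{-1}]$ and mass $\hat n_q$ on each $J_q$. By \cite[Lemmas 5.1 and 5.5]{BGG}, the functional
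$$
I_V[\rho]=\theta\iint\ln|x-y|\,\rho(dx)\rho(dy)-\int V\,d\rho
$$
has a unique maximizer $\mu$ on $\Theta$, and one can choose the constant in \eqref{eq_zeta} on each $J_q$ so that $\mu(x)=0$ where $\zeta>0$ and $\mu(x)=\theta^{-1}$ where $\zeta<0$. The function $\zeta$ is continuous. By Assumption \ref{Ass_intervals} it has a zero in every $J_q$. Define
$$
K=\{x\in J:\zeta(x)=0\},\qquad \Sigma=\text{interior of }K,\qquad S=\bigl\{x\in\Sigma:\mu(x)\in\{0,\theta^{-1}\}\bigr\}.
$$
Lemma \ref{Lemma_reg} shows that $S$ is well defined and closed in $\Sigma$.

\begin{assumption}\label{Ass_contact}
The set $K$ has finitely many connected components, and $S$ is polar.
\end{assumption}

Each component of $J\setminus K$ is void or saturated, and has at least one endpoint in $K$. We call it a \emph{gap} if both of its endpoints are in $K$. Let $A_1,\dots,A_\g$ be the gaps and put $\omega_s=\omega_{A_s}$. Note that $\g=0$ exactly when each $K\cap J_q$ is connected. For each gap fix a smooth function $\chi_s$ increasing from $0$ to $1$, with $\chi_s'$ compactly supported in $A_s$, and set
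$$
H_s=\L_{\chi_s},\qquad \overline H_s=H_s-\E H_s .
$$
Assumptions \ref{Ass_intervals} and \ref{Ass_potential} are in force in Sections \ref{Section_coupling}--\ref{Section_CLT}.

\section{The coupling}\label{Section_coupling}

The new difficulty is that particles with different labels live on different lattices. A shift of the labels must then be accompanied by a shift in space, and the potential no longer cancels. This is where the bound on $V_N''$ enters.

\begin{proposition}\label{Prop_coupling}
Suppose that $\Phi:\W_N\to\R$ changes by at most $T/N$ under each jump, and let $\P'$ be proportional to $e^\Phi\P$. There are an integer $m_0\le C(1+T)$ and a coupling of $\P$ and $\P'$ such that $\ell'_{i-m_0}\le\ell_i$ and $\ell_{i-m_0}\le\ell'_i$ for all $m_0<i\le N$. In particular, $|h'-h|\le m_0$.
\end{proposition}
\begin{proof}
Given $m\ge1$, choose $\delta\in[0,1)$ with $\theta m+\delta\in\Z$. We check the conditions of Lemma \ref{Lemma_Holley}. Take an ordered pair with $\ell_i<\ell'_{i-m}-\delta+1$. Different intervals are at distance at least $cN$, so $i-m$ and $i$ are in the same group. Let $(a,b)$ be its interval. The number $\ell_i-\ell'_{i-m}+\delta$ is an integer, which gives (a). Put $t=\ell_i$, so that $\ell'_{i-m}=t+\delta$.

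Suppose that $\ell_i$ can jump left. If $i-m-1$ is in the group, then $\ell'_{i-m-1}\le\ell_{i-1}+\delta\le\ell'_{i-m}-\theta-1$. Otherwise $i-m$ is its first label, and $\ell'_{i-m}\ge\ell_i>a+1$. In both cases $\ell'_{i-m}$ can jump left, which is (b). The mirror argument shows that $\ell_i$ can jump right whenever $\ell'_{i-m}$ can. To prove (c) we may assume that both can.

The pair interaction again contributes \eqref{eq_gain}, now with $\kappa$ from \eqref{eq_kappa}, and every bracket is nonnegative. Put $s_-=t-a$ and $s_+=b-t-1-\delta$, so that $\theta\le s_\pm\le CN$. If $j$ is one of the first $m$ labels of the group, then $t-\ell_j\le s_-$ and $t-y_j\ge s_-+cN$. If $j$ is one of the $m$ integers following its last label, then $y_j-t-1\le s_+$ and $\ell_j-t-1\ge s_++cN$. For $s=s_\pm$,
$$
\kappa(s)-\kappa(s+cN)\ge\ln\Bigl(1+\frac{\theta cN}{s(s+cN+\theta)}\Bigr)\ge\frac{c_1}{s}
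$$
with a constant $c_1>0$. Thus \eqref{eq_gain} is at least $c_1m/\min(s_-,s_+)$.

The weight and the tilt contribute, in absolute value, at most
$$
\Bigl|\ln\frac{w(t+1;N)}{w(t;N)}-\ln\frac{w(t+\delta+1;N)}{w(t+\delta;N)}\Bigr|+\frac TN
\le\frac1N\sup_{t\le y\le t+1+\delta}\bigl|V_N''(y/N)\bigr|+\frac TN\le\frac{C(1+T)}{\min(s_-,s_+)} .
$$
So (c) holds for $m=\lceil C(1+T)/c_1\rceil$, and it also holds with $\P$ and $\P'$ exchanged. Lemma \ref{Lemma_Holley} gives a coupling satisfying \eqref{eq_ordered}. Neighboring particles are at distance at least $\theta$, so we can take $m_0=m+\lceil1/\theta\rceil$.
\end{proof}

Taking $\Phi=\L_g$, we see that \eqref{eq_response}, \eqref{eq_equicont} and \eqref{eq_contig} hold for the discrete model.

\section{Law of Large Numbers}\label{Section_LLN}

The results of this section are of a standard type, cf.\ \cite{BGG}, \cite{BoGG}. We give proofs because our assumptions include no rates of convergence.

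\subsection{Limit shape}

\begin{proposition}\label{Prop_LLN}
The measures $\mu_N$ converge to $\mu$ weakly, in probability.
\end{proposition}
\begin{proof}
Take any sequence of configurations whose empirical measures converge to some $\rho$. Since $\ell_j-\ell_i\ge\theta(j-i)$, we have $\rho\in\Theta$. For the same reason, pairs with $x_j-x_i\le\eps$ contribute $O(N^2\eps\ln\frac1\eps)$ to $\sum_{i<j}\ln(x_j-x_i)$. Hence
$$
\ln\bigl(Z_N\P(\ell)\bigr)=\theta N(N-1)\ln N+N^2\bigl(I_V[\rho]+o(1)\bigr).
$$
Rounding the quantiles of $\mu$ gives such a sequence with $\rho=\mu$. By compactness and uniqueness of the maximizer, each configuration with $\mu_N$ outside a given neighborhood of $\mu$ has probability at most $e^{-cN^2}$. There are only $e^{O(N\ln N)}$ configurations.
\end{proof}

\subsection{Voids and saturated regions}

\begin{proposition}\label{Prop_frozen}
Fix $\eps>0$. With probability tending to $1$, every $x_i$ is within $\eps$ of $\{\zeta\le0\}$, and every $x_i$ which can jump in at least one direction is within $\eps$ of $\{\zeta\ge0\}$.
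\end{proposition}
\begin{proof}
Take a sequence of configurations which violate the conclusion and satisfy $\mu_N\to\mu$. Along a subsequence the violation is of a fixed type, and the offending particle $x_i$ converges to a point $x\in J\setminus K$. Let $y\in K$ be an endpoint of the component containing $x$. By symmetry we may assume that $y<x$. Let $j$ be the first label in the group of $i$ with $x_j\ge y$. We construct $\tilde\ell\in\W_N$ such that $N^{-1}\ln(\P(\tilde\ell)/\P(\ell))$ has a positive limit.

\emph{Case $\zeta(x)>0$.} Here $i-j=o(N)$. Remove $\ell_i$, move $\ell_j,\dots,\ell_{i-1}$ to the right by $\theta$, and insert a particle with label $j$ at the first admissible site in $[Ny,\infty)$. This site is at most $\ell_j$ and equals $Ny+o(N)$. The result lies in $\W_N$.

Moving the block changes $\w$, for a label $l$ inside the block and a label $l'$ outside it, by $O(1/|l-l'|)$. These changes sum to $o(N)$. The potential energy of the block also changes by $o(N)$, by uniform integrability of $V_N'$. The separation of the particles gives
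$$
\sum_{l\ne i}\w(|\ell_i-\ell_l|)=2\theta(N-1)\ln N+2\theta N\int\ln|x-t|\,\mu(dt)+o(N),
$$
and the same formula holds for the inserted particle with $y$ in place of $x$. So the limit is $\zeta(x)-\zeta(y)=\zeta(x)>0$.

\emph{Case $\zeta(x)<0$.} The density is $\theta^{-1}$ on $(y,x)$. If particle $i$ can jump left, then particle $i-1$ can jump right and $x_{i-1}\to x$. So we may assume that particle $i$ can jump right. Move $\ell_j,\dots,\ell_i$ to the right by $1$. Then
$$
\ln\frac{\P(\tilde\ell)}{\P(\ell)}=\sum_{l=j}^i\Bigl[\ln\frac{w(\ell_l+1;N)}{w(\ell_l;N)}
+\sum_{l'<j}\kappa(\ell_l-\ell_{l'})-\sum_{l'>i}\kappa(\ell_{l'}-\ell_l-1)\Bigr].
$$
For any $\eps'>0$, the pairs with $|l-l'|\le\eps'N$ contribute $O(\eps'N)$. By \eqref{eq_kappa} and uniform integrability of $V_N'$, the sum divided by $N$ tends to
$$
\frac1\theta\int_y^x\Bigl[-V'(s)+2\theta\int_{\R\setminus[y,x]}\frac{\mu(dt)}{s-t}\Bigr]ds=-\frac{\zeta(x)}\theta>0 .
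$$
The equality holds because the logarithmic potential of $\mu|_{[y,x]}$ has the same value at $x$ and at $y$.

It follows by contradiction that there are $c>0$ and a neighborhood $\mathcal U$ of $\mu$ with the following property: for each violating configuration with $\mu_N\in\mathcal U$, a modification of one of these two kinds, or its mirror image, multiplies the probability by at least $e^{cN}$. A given configuration is the outcome of $O(N^3)$ modifications, since one recovers $\ell$ from $\tilde\ell$, the kind of modification, $i$, $j$ and $\ell_i$. The violating configurations with $\mu_N\in\mathcal U$ thus have total probability $O(N^3e^{-cN})$. Proposition \ref{Prop_LLN} handles the others.
\end{proof}

\begin{corollary}\label{Cor_gaps}
Suppose that Assumption \ref{Ass_contact} holds.
\begin{enumerate}
\item With probability tending to $1$, $H_s$ is an integer if $A_s$ is void, and is within $O(1/N)$ of a deterministic translate of $\theta^{-1}\Z$ if $A_s$ is saturated.
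\item For smooth $g$, each weak--$*$ limit point $u$ of $u_N^g$ is constant on each gap and vanishes almost everywhere on the rest of $\R\setminus\Sigma$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $f$ be smooth, with $f'$ compactly supported in the interior of a component $A$ of $J\setminus K$. We work on the event of Proposition \ref{Prop_frozen} with small $\eps$, and with $\mu_N$ close to $\mu$. If $A$ is void, then $\L_f=Nf(-\infty)+h(t)\int f'$, where $t$ is a fixed interior point of $A$. If $A$ is saturated, then $\ell_i=\lambda+\theta i$ for all particles in an interval around the support of $f'$, where $\lambda$ lies in a deterministic translate of $\Z$. The midpoint rule then gives
$$
\L_f=\sum_{i=1}^Nf\Bigl(\frac{\lambda+\theta i}N\Bigr)=c_N(f)+\frac\lambda\theta\int f'+O(1/N)
$$
with deterministic $c_N(f)$. Taking $f=\chi_s$ proves (1).

By \eqref{eq_contig}, these formulas hold with probability tending to $1$ for both configurations in the coupling of $\P$ and $\P^g$. The difference of the two values of $\L_f$ is bounded. For $A=A_s$ we get $\int f'u=\int\chi_s'u\cdot\int f'$, so $u$ is constant on $A_s$. If $A$ is not a gap, it contains an endpoint of some $J_q$. Then $h(t)$, respectively $\lambda$, takes a fixed value on our event, and $\int f'u=0$. Finally, $u=0$ outside $J$ because the group sizes are fixed.
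\end{proof}

\section{Nekrasov's equation}\label{Section_Nekrasov}

\subsection{Transition measures}
Put $p_i^\pm(\ell)=\theta\prod_{j\ne i}\bigl(1\pm\frac\theta{\ell_i-\ell_j}\bigr)\ge0$ and
$$
\nu^-=\frac1N\sum_ip_i^-\delta_{x_i},\qquad \nu^+=\frac1N\sum_ip_i^+\delta_{x_i+1/N}.
$$
These measures arise from the partial fraction expansions
\begin{gather*}
Y^-(z;\ell):=\prod_i\Bigl(1-\frac\theta{Nz-\ell_i}\Bigr)=1-\int\frac{\nu^-(dx)}{z-x},\\
Y^+(z;\ell):=\prod_i\Bigl(1+\frac\theta{Nz-\ell_i-1}\Bigr)=1+\int\frac{\nu^+(dx)}{z-x}.
\end{gather*}
Both have mass $\theta$, so $|Y^\pm(z)|\le1+\theta/|\Im z|$. By Proposition \ref{Prop_LLN}, $Y^\pm(z)\to e^{\pm\theta G(z)}$ in probability for nonreal $z$. Thus $\E\nu^\pm$, and also $\E^g\nu^\pm$, converge weakly to the measures $\nu^\pm_\infty$ with Stieltjes transforms $\pm(e^{\pm\theta G}-1)$.

Let $r_N(x)=w(Nx;N)/w(Nx-1;N)$. Assumption \ref{Ass_potential} implies that $V_N''\to V''$ in $L^2_{\rm loc}$, so $r_N\to e^{-V'}$ in $H^1_{\rm loc}(J^\circ)$. The first identity below is the real--variable form of \cite[Theorem 4.1]{BGG}.

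\begin{lemma}\label{Lemma_Nek}
Let $I\subset J^\circ$ be a compact interval. For continuous $\psi$ supported in $I$,
$$
\E\,\nu^-(\psi)=\E\,\nu^+(r_N\psi).
$$
Moreover, $\E\bigl[(p_i^+)^2\,\mathbf 1_{x_i+1/N\in I}\bigr]\le C$ for every $i$.
\end{lemma}
\begin{proof}
If $\ell$ and $\ell+e_i$ both lie in $\W_N$, then \eqref{eq_kappa} gives
\begin{equation}\label{eq_balance}
\P(\ell+e_i)\,p_i^-(\ell+e_i)=r_N(x_i+1/N)\,\P(\ell)\,p_i^+(\ell).
\end{equation}
In $I$ a jump can only be blocked by a neighbor at distance $\theta$, and then the corresponding $p_i^\pm$ vanishes. Multiplying \eqref{eq_balance} by $\psi(x_i+1/N)$ and summing proves the identity.

Next, put $d_j=\ell_i-\ell_j$. When the jump is allowed, $d_j(d_j+1)\ge\theta^2(i-j)^2$, and therefore
$$
p_i^+(\ell)\,p_i^-(\ell+e_i)=\theta^2\prod_{j\ne i}\Bigl(1+\frac{\theta(1-\theta)}{d_j(d_j+1)}\Bigr)\le C .
$$
Multiply \eqref{eq_balance} by $p_i^+(\ell)$, sum over $\ell$, and use that $r_N\ge c$ on $I$.
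\end{proof}

For smooth $g$ the lemma applies to $\P^g$ as well, with $r_N(x)$ multiplied by $e^{g(x)-g(x-1/N)}$.

\subsection{An a priori estimate}
Fix a smooth $g$ and let $(\ell,\ell')$ be the coupling of $\P$ and $\P^g$ from Proposition \ref{Prop_coupling}. We have
$$
\ln Y^-(z)=-\sum_i\int_0^{\theta/N}\frac{ds}{z-x_i-s},\qquad
\ln Y^+(z)=\sum_i\int_{(1-\theta)/N}^{1/N}\frac{ds}{z-x_i-s}.
$$
Let $v^\pm(x)$ be the average of $(h'-h)(x-s)$ over the corresponding range of $s$. These functions are uniformly bounded, have uniformly bounded supports, and satisfy
\begin{equation}\label{eq_ratio}
Y^\pm(z;\ell')=Y^\pm(z;\ell)\exp\bigl(\pm\theta D_{v^\pm}(z)/N\bigr).
\end{equation}
Let $\sigma_N^\pm=N\bigl(\nu^\pm(\ell')-\nu^\pm(\ell)\bigr)$. This random signed measure has Stieltjes transform $\Xi^\pm(z)=\pm N(Y^\pm(z;\ell')-Y^\pm(z;\ell))$. For $z=x+\i\eta$ with $\eta>0$, the inequality $|e^a-e^b|\le|a-b|(|e^a|+|e^b|)$ gives
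\begin{equation}\label{eq_Xi}
|\Xi^\pm(z)|\le\min\bigl(N,\theta|D_{v^\pm}(z)|\bigr)\bigl(|Y^\pm(z;\ell)|+|Y^\pm(z;\ell')|\bigr)\le C\eta^{-1}(1+\eta^{-1}).
\end{equation}
We will have to test $\sigma_N^+$ against $r_N\psi$, which has only one derivative under control.

\begin{lemma}\label{Lemma_Sobolev}
Let $I\subset J^\circ$ be a compact interval. Then $\E|\sigma_N^+(\varphi)|\le C\|\varphi'\|_{L^2}$ for all $\varphi\in H^1(\R)$ supported in $I$.
\end{lemma}
\begin{proof}
Choose compact intervals $I\subset I_1\subset I_2\subset J^\circ$, each inside the interior of the next. We first show that
\begin{equation}\label{eq_area}
\E\int_0^\infty\!\!\int_{I_1}\eta\,|\Xi^+(x+\i\eta)|^2\,dx\,d\eta\le C .
\end{equation}
For either of the two configurations, let $F$ be the Stieltjes transform of $\nu^+|_{I_2}$, and let $\Pi=N^{-1}\sum(p_i^+)^2$, summed over the atoms in $I_2$. Then $|Y^+-F|\le C$ above $I_1$, and $\E\Pi\le C$ by Lemma \ref{Lemma_Nek}. The atoms are $\theta/N$--separated, so the bound $2p_i^+p_j^+\le (p_i^+)^2+(p_j^+)^2$ yields
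\begin{equation}\label{eq_F}
\int_\R|F(x+\i\eta)|^2dx=\frac1{N^2}\sum_{i,j}\frac{4\pi\eta\,p_i^+p_j^+}{(x_i-x_j)^2+4\eta^2}\le C\Bigl(1+\frac1{N\eta}\Bigr)\Pi .
\end{equation}
For $\eta\le2/N$ we take $N$ in the minimum in \eqref{eq_Xi}. By \eqref{eq_F}, this region contributes $O(1)$ to \eqref{eq_area}.

For $\eta>2/N$ we take $\theta|D_{v^+}|$. Recall that every $\Upsilon$ in the Hardy space $\mathcal H^2$ of the upper half--plane satisfies $\iint\eta|\Upsilon'|^2\,dx\,d\eta=\frac14\|\Upsilon\|^2_{L^2(\R)}$. In particular $\iint\eta|D_{v^+}|^2\le C$, which takes care of $Y^+-F$. Now put
$$
F_1(z)=F(z+\i/N),\qquad U(z)=\int\frac{v^+(y)\,dy}{z+\i/N-y}.
$$
Then $U'(z)=-D_{v^+}(z+\i/N)$ and $|\Im U|\le\pi\|v^+\|_\infty$, so $e^{\pm\i U}$ are uniformly bounded. The identity
$$
F_1U'=-\i e^{-\i U}\bigl(F_1e^{\i U}\bigr)'+\i F_1'
$$
and \eqref{eq_F} give $\iint\eta|F_1U'|^2\le C\|F_1\|_{L^2}^2\le C\Pi$. Since $\eta\le2(\eta-1/N)$ in our region, \eqref{eq_area} follows.

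By density we may assume that $\varphi$ is smooth. Taking Fourier transforms, one checks that
$$
\sigma_N^+(\varphi)=\frac4\pi\int_0^\infty\!\!\int_\R\eta\,\Im\Xi^+(x+\i\eta)\,(P_\eta*\varphi)''(x)\,dx\,d\eta,\qquad
\iint\eta|(P_\eta*\varphi)''|^2=\tfrac14\|\varphi'\|_{L^2}^2 .
$$
The part $x\in I_1$ of the first integral is bounded by the Cauchy--Schwarz inequality and \eqref{eq_area}. For $x\notin I_1$ let $d\ge c$ be the distance from $x$ to $I$. Then $|(P_\eta*\varphi)''(x)|\le C\|\varphi\|_{L^1}\eta(d^2+\eta^2)^{-2}$. By \eqref{eq_Xi} the integrand is at most $C\|\varphi\|_{L^1}(1+\eta)(d^2+\eta^2)^{-2}$, which is integrable. Finally, $\|\varphi\|_{L^1}\le C\|\varphi'\|_{L^2}$.
\end{proof}

\subsection{Linearization}

\begin{proposition}\label{Prop_linear}
For smooth $g$, each weak--$*$ limit point $u$ of $u_N^g$ satisfies \eqref{eq_linear}.
\end{proposition}
\begin{proof}
We work along the subsequence defining $u$. For fixed nonreal $z$, the variables $D_{v^\pm}(z)$ are bounded and their means tend to $D_u(z)$. The variables $Y^\pm(z;\ell)$ are bounded and converge in probability. So \eqref{eq_ratio} gives
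$$
\E\,\Xi^\pm(z)\to\theta e^{\pm\theta G(z)}D_u(z).
$$
The bound \eqref{eq_Xi} allows us to pass to the limit in the Helffer--Sj\"ostrand formula. Hence $\E\sigma_N^\pm$ converge, as distributions, to
$$
\sigma^\pm=-\frac\theta\pi\lim_{\eta\downarrow0}\Im\bigl[e^{\pm\theta G}D_u\bigr](\cdot+\i\eta).
$$
By Lemma \ref{Lemma_Sobolev}, $\E\sigma_N^+$ also converges weakly in $H^{-1}_{\rm loc}(J^\circ)$.

Subtract the identities of Lemma \ref{Lemma_Nek} for $\P^g$ and $\P$. For $\psi\in C_c^\infty(J^\circ)$ this gives
$$
\E\sigma_N^-(\psi)=\E\sigma_N^+(r_N\psi)+\E^g\int r_N(x)\psi(x)\,N\bigl(e^{g(x)-g(x-1/N)}-1\bigr)\,\nu^+(dx).
$$
Since $r_N\psi\to e^{-V'}\psi$ strongly in $H^1$, we obtain
\begin{equation}\label{eq_limit_Nek}
\sigma^--e^{-V'}\sigma^+=e^{-V'}g'\,\nu^+_\infty\quad\text{on }J^\circ .
\end{equation}
On $\Sigma$, Lemma \ref{Lemma_reg} lets us multiply the boundary values of $e^{\pm\theta G}$ and $D_u$. It also gives
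$$
e^{-\theta G(\cdot+\i0)}=e^{-V'/2}e^{\i\pi\theta\mu},\qquad e^{-V'}e^{\theta G(\cdot+\i0)}=e^{-V'/2}e^{-\i\pi\theta\mu}.
$$
Therefore \eqref{eq_limit_Nek} becomes
$$
e^{-V'/2}\sin(\pi\theta\mu)\bigl(2\theta\Re D_u(\cdot+\i0)+g'\bigr)=0\quad\text{in }H^{-1}_{\rm loc}(\Sigma).
$$
The reciprocal of the prefactor lies in $H^1_{\rm loc}(\Sigma\setminus S)$, which finishes the proof.
\end{proof}

\section{Central Limit Theorem}\label{Section_CLT}

For Lipschitz $f$ define
$$
X_f=\Lb_f-\sum_{s=1}^\g\overline H_s\int_\R f'(x)\omega_s(x)\,dx .
$$

\begin{theorem}\label{Theorem_main}
Under Assumptions \ref{Ass_intervals}--\ref{Ass_contact}, all exponential moments of the $\overline H_s$ are bounded in $N$. For every Lipschitz $f$ and every $\tau\in\R^\g$,
\begin{equation}\label{eq_main}
\lim_{N\to\infty}\frac{\E\exp\bigl(X_f+\sum_s\tau_s\overline H_s\bigr)}{\E\exp\bigl(\sum_s\tau_s\overline H_s\bigr)}=\exp\Bigl(\frac12\C(f,f)\Bigr),
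\end{equation}
where $\C$ is given by \eqref{eq_cov}. Consequently, the $X_f$ converge jointly, in distribution and in moments, to centered Gaussian variables with covariance $\C$. In every subsequential limit these are independent of $(\overline H_s)_s$. If each $K\cap J_q$ is connected, then $X_f=\Lb_f$.
\end{theorem}
\begin{proof}
The first claim follows from \eqref{eq_equicont}. Put $f^\circ=f-\sum_s\chi_s\int f'\omega_s$, so that $X_f=\Lb_{f^\circ}$. We have $(f^\circ)'=f'$ on $\Sigma$. Also $\int(f^\circ)'\omega_s=0$ for all $s$, because $\int\chi_s'\omega_{s'}=\delta_{ss'}$.

Assume first that $f$ is smooth, and let $g_t=tf^\circ+\sum_s\tau_s\chi_s$. Then $g_t'=tf'$ on $\Sigma$. By Corollary \ref{Cor_gaps}, Proposition \ref{Prop_linear} and Lemma \ref{Lemma_unique}, each weak--$*$ limit point of $u_N^{g_t}$ has the form
$$
\frac{t\,\mathbf 1_\Sigma(x)}{2\pi^2\theta}\int_\Sigma\mathcal G(x,y)f'(y)\,dy+\sum_sc_s\omega_s(x).
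$$
The constants $c_s$ may depend on the subsequence, but they disappear on integration against $(f^\circ)'$. Hence $\int(f^\circ)'u_N^{g_t}\,dx\to t\,\C(f,f)$. By \eqref{eq_response} and bounded convergence, $\Psi_N(g_1)-\Psi_N(g_0)\to\frac12\C(f,f)$. This is \eqref{eq_main}.

For Lipschitz $f$, the derivatives of its mollifications are uniformly bounded and converge to $f'$ in $L^1_{\rm loc}$. The quantity under the limit in \eqref{eq_main} converges under this approximation uniformly in $N$, by \eqref{eq_equicont}, and the right--hand side converges too. So \eqref{eq_main} holds for $f$. The remaining claims follow from the convergence of Laplace transforms and the linearity of $f\mapsto X_f$.
\end{proof}

\section{Examples and counterexamples}\label{Section_examples}

\subsection{Potentials on the whole line}

\begin{proof}[Proof of Theorems \ref{Theorem_one_cut} and \ref{Theorem_analytic}]
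Under \eqref{eq_line}, \cite[Theorem 10.1]{BGG} states that for large $L$ all the $x_i$ lie in $[-L,L]$ with probability at least $1-Ce^{-cN}$. Conditioning on this event changes the moments of $\Lb_f$, for bounded $f$, by $o(1)$. The conditioned measure satisfies Assumptions \ref{Ass_intervals} and \ref{Ass_potential} with $k=1$ and $V_N=V$. By Proposition \ref{Prop_LLN} its equilibrium measure does not depend on large $L$. Since $\zeta(x)\to+\infty$ as $|x|\to\infty$, we may assume that $\{\zeta\le0\}\subset(-L,L)$. In view of Theorem \ref{Theorem_main} and Corollary \ref{Cor_gaps}, it remains to verify Assumption \ref{Ass_contact} for analytic $V$.

Following \cite{BGG}, consider
$$
R=e^{-\theta G}+e^{-V'}e^{\theta G},\qquad Q=e^{-\theta G}-e^{-V'}e^{\theta G}.
$$
Lemma \ref{Lemma_Nek} gives $\nu^-_\infty=e^{-V'}\nu^+_\infty$ on $(-L,L)$. So $R$ has no jump across this interval, and $R$ and $Q^2=R^2-4e^{-V'}$ are real analytic on it. If $Q$ vanished identically, the density would be constant on $(-L,L)$, which it is not. Hence $Q^2$ has finitely many zeros in a compact subinterval of $(-L,L)$ containing $K$.

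Consider an interval free of these zeros. The boundary values of $e^{-\theta G}$ and $e^{-V'}e^{\theta G}$ there are $(R\pm Q)/2$. If $Q^2<0$, they are not real, so $0<\mu(x)<\theta^{-1}$ and $\zeta=0$. If $Q^2>0$, they are distinct real numbers with product $e^{-V'}$, so $\zeta'=V'-2\theta\Re G(\cdot+\i0)$ does not vanish. Thus $K$ has finitely many components and $S$ is finite.
\end{proof}

\begin{remark}
The lattice term in Theorem \ref{Theorem_main} cannot be omitted even when there is only one band. This is the ``birth of a cut'' of \cite{Ey}. Let $k=1$, let $\zeta\ge0$, and let $K$ consist of a closed band and a point $x_0$ to its right. Fix $t$ in the gap, and a smooth bump $\chi\ge0$ supported to the right of $t$ with $\chi(x_0)>0$. Consider the potential $V-s\chi$.

For fixed $s<0$, Proposition \ref{Prop_frozen} gives $\P(h(t)=0)\to1$. For fixed $s>0$, the measure $\mu$ violates the variational conditions, so the new equilibrium measure charges the support of $\chi$, and $\P(h(t)=0)\to0$. By continuity there are $s_N\to0$ such that $\P(h(t)=0)=1/2$ for $V_N=V-s_N\chi$. Every limit law of $\overline H_1$ then has an atom of mass $1/2$.
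\end{remark}

\subsection{Krawtchouk ensemble and sharpness of the exponents}\label{Section_sharp}
Take $k=1$, $a_1(N)=0$, $b_1(N)=4\theta N+O(1)$ and
\begin{equation}\label{eq_Kraw}
w_0(x;N)=\frac1{\Gamma(x)\Gamma(b_1(N)-x)} .
\end{equation}
After normalization this weight satisfies Assumption \ref{Ass_potential}, with limit $V_0(x)=x\ln x+(4\theta-x)\ln(4\theta-x)$. By \cite[Section 9.1]{BGG}, the function $ze^{-\theta G}+(4\theta-z)e^{\theta G}$ is constant, and its value at infinity is $2\theta$. Solving for $G$, we find that $\mu$ is supported on $[(2-\sqrt3)\theta,(2+\sqrt3)\theta]$ and that $\mu(x)<1/(2\theta)$.

This picture is stable. Let $V=V_0+W$, where $\|W\|_{C^{1,3/4}}<\eps_0$ and $\eps_0$ is small. For $W=0$, the center and radius of the support minimize the strictly convex function
$$
(y,\rho)\mapsto\frac1\pi\int_0^\pi V(y+\rho\cos t)\,dt-2\theta\ln\rho .
$$
For small $W$ this function therefore has a critical point nearby. Put $a_\pm=y\pm\rho$ at that point. The classical one--cut formulas \cite[Chapter IV]{ST} give a probability measure on $[a_-,a_+]$ with density $\frac{B(x)}{2\pi\theta}\sqrt{(x-a_-)(a_+-x)}$, where
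$$
B(x)=\frac1\pi\int_{a_-}^{a_+}\frac{V'(x)-V'(t)}{x-t}\,\frac{dt}{\sqrt{(t-a_-)(a_+-t)}} .
$$
Its effective potential is constant on $[a_-,a_+]$ and has derivative $B(x)\sqrt{(x-a_-)(x-a_+)}$ outside, with the root behaving like $x$ at infinity. We have $V_0''\ge1/\theta$, and $W$ contributes $O(\eps_0)$ to $B$, uniformly in $x$. So $B\ge c$ and the density stays below $\theta^{-1}$. Hence this measure is $\mu$, the set $K$ is the closure of one band with a void on each side, and the edges are of square--root type.

If $W$ is also a polynomial, the weight $w_0(x;N)e^{-NW(x/N)}$ is thus analytic and off--critical, vanishes at the endpoints, and satisfies the assumptions of \cite[Corollary 1.10]{GH}. That result says the following. Let $F$ be the distribution function of $\mu$, and let $\gamma_i=F^{-1}((i-\frac12)/N)$. For every $\eps>0$, with probability at least $1-e^{-c\ln^2N}$,
$$
|x_i-\gamma_i|\le N^{\eps-2/3}\,i^{-1/3},\qquad 1\le i\le (N+1)/2,
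$$
and symmetrically at the right edge. Put $d_i=NF(x_i)-(i-1)$. Since the edges are of square--root type and $|d_i|\le N$, there is a nondecreasing sequence $R_N\to\infty$ such that
\begin{equation}\label{eq_rigid}
R_N=N^{o(1)},\qquad \E\max_i|d_i|^3\le R_N^3 .
\end{equation}

The counterexamples use the fact that, for irrational $\theta$, the fractional part of $\ell_i$ reveals the label $i$.

\begin{proof}[Proof of Theorem \ref{Theorem_sharp}]
Fix a polynomial $W$ as above. By Dirichlet's theorem there are arbitrarily large integers $n$ and numbers $\gamma\in n\theta+\Z$ with $0<|\gamma|\le1/n$. For each of them take the largest $N$ with $R_N^{10}\le1/|\gamma|$. We work along this sequence of $N$, on which $n\le1/|\gamma|=N^{o(1)}$. Put
$$
\vartheta(x)=2\pi N\bigl(\gamma F(x)-nx\bigr).
$$
Since $\ell_i\in\theta(i-1)+\Z$, we have
\begin{equation}\label{eq_phase}
\vartheta(x_i)\equiv2\pi\gamma d_i\pmod{2\pi}.
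\end{equation}
Fix a smooth nonconstant $f$ with $f'$ supported in $[\theta,3\theta]$, so small that $|f'|\le\mu$ for all $W$ under consideration. Write $f=\phi\circ F$, where $\phi$ is smooth and $|\phi'|\le1$. Put $c_N=\sum_i\phi(\frac{i-1}N)$.

\smallskip
\emph{Part (1).} Take $W=0$ and
$$
f_N(x)=\frac{\phi'(F(x))\sin\vartheta(x)}{2\pi\gamma N}.
$$
Then $\|f_N\|_\infty\le N^{-1+o(1)}$ and $\|f_N'\|_\infty\le N^{o(1)}$. So $f_N\to0$ in the Fr\'echet space $\mathcal X=\bigcap_{\alpha<1}C^\alpha$. By \eqref{eq_phase} and Taylor's formula, both $\L_{f_N}$ and $\L_f-c_N$ equal
$$
\frac1N\sum_i\phi'(F(x_i))\,d_i+O\Bigl(\gamma^2\max_i|d_i|^3+\frac1N\max_id_i^2\Bigr).
$$
The error tends to zero in mean, by \eqref{eq_rigid}. Theorem \ref{Theorem_main} then shows that $\Lb_{f_N}$ has a nondegenerate Gaussian limit.

Let $T_Ng$ be the difference of the values of $\L_g$ at two independent samples. The $T_N$ are continuous linear maps from $\mathcal X$ to the space of random variables with the topology of convergence in probability. If (1) were false, $(T_Ng)_N$ would be bounded in probability for every $g\in\mathcal X$. The Banach--Steinhaus theorem would then make the $T_N$ equicontinuous, and $T_Nf_N$ would tend to $0$ in probability. This is a contradiction.

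\smallskip
\emph{Part (2).} We first find a small perturbation of the potential which makes $\Var\L_f$ small for one large $N$. Write $R=R_N$ and $M=R^2$. Take a smooth $\chi$ with values in $[0,1]$, compactly supported in the band and equal to $1$ near $[\theta,3\theta]$. Put
$$
\psi_N=\frac R{\gamma^2N}\,\chi\cdot(1-\cos\vartheta),\qquad
\Lambda(s)=\ln\E\exp\bigl(s(\L_f-c_N)-\L_{\psi_N}\bigr).
$$
By \eqref{eq_phase}, $0\le\psi_N(x_i)\le2\pi^2Rd_i^2/N$. Jensen's inequality and \eqref{eq_rigid} give $\Lambda(0)\ge-2\pi^2R^3$.

Let $|s|\le M$, and consider the $i$th term $s\bigl(f(x_i)-\phi(\frac{i-1}N)\bigr)-\psi_N(x_i)$ of the exponent.
\begin{itemize}
\item If $|d_i|\le\frac1{2|\gamma|}$ and $\chi(x_i)=1$, it is at most $(M|d_i|-8Rd_i^2)/N\le R^3/N$.
\item If $|d_i|\le\frac1{2|\gamma|}$ and $\chi(x_i)\ne1$, it is nonpositive, because $\phi$ is constant between $F(x_i)$ and $\frac{i-1}N$.
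\item If $|d_i|>\frac1{2|\gamma|}$, it is at most $M|d_i|/N$.
\end{itemize}
Hence the exponent is at most $R^3+\Phi$, where
$$
\Phi=\frac{2M}N\sum_i\Bigl(|d_i|-\frac1{4|\gamma|}\Bigr)_+ .
$$
Proposition \ref{Prop_coupling} applies to $\Phi$ with $T=2M/\theta$. In its coupling, $\max_i|d_i(\ell')|\le\max_i|d_i(\ell)|+m_0$, and $m_0\le CM\le\frac1{4|\gamma|}$. By convexity of $t\mapsto\ln\E e^{t\Phi}$,
$$
\ln\E e^\Phi\le\E\,\Phi(\ell')\le2M\,\E\max_i|d_i(\ell)|\le2R^3 .
$$
Thus $\Lambda(\pm M)\le3R^3$, and there is $s_N\in[-M,M]$ with
$$
\Lambda''(s_N)=\frac{\Lambda(M)+\Lambda(-M)-2\Lambda(0)}{M^2}\le\frac CR\to0 .
$$
The number $\Lambda''(s_N)$ is the variance of $\L_f$ after $(\psi_N-s_Nf)/N$ is added to the potential. This increment has $C^1$ norm at most $N^{-1+o(1)}$ and $C^2$ norm at most $N^{o(1)}$. It therefore tends to zero in $C^{1,\alpha}$ for every $\alpha<1$.

We now iterate, starting from $W_0=0$. For fixed $N$, the variance is continuous in the potential with respect to the uniform norm. So we may replace the increment by a polynomial close to it in $C^2$. Given $W_{j-1}$, we obtain $N_j>N_{j-1}$ and a polynomial $W_j$ such that $\Var\L_f<1/j$ at $N=N_j$, while $W_j-W_{j-1}$ is as small as we wish in $C^{1,1-1/(j+3)}$. Choose these norms so that their sum is below $\eps_0$, and so that all later increments together change the variance at $N_j$ by less than $1/j$.

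The limit $W=\lim_jW_j$ lies in every $C^{1,\alpha}$ with $\alpha<1$, and $\|W\|_{C^{1,3/4}}<\eps_0$ (we normalize the H\"older norms to increase with the exponent). Its contact set is the closure of one band, on which $f$ is not constant, so $\C(f,f)>0$. On the other hand, $\Var\L_f<2/j$ at $N=N_j$.
\end{proof}

\end{document}
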